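\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\pre}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\left\| #1\right\|}
\newcommand{\MARK}{\textup{\textsf{MARK}}}
\newcommand{\ADAPT}{\textup{\textsf{ADAPT}}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\rho}{\varrho}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
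\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\osc}{osc}
\setlist{itemsep=2pt, topsep=2pt}

\title{Marking with memory and instance optimal\\ adaptive methods for operator equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study the optimality of adaptive algorithms for operator equations on domains and non-smooth manifolds.
Besov regularity describes how well a solution can be approximated with $n$ degrees of freedom, and many adaptive schemes are known to reproduce the resulting \emph{rate}.
We prove that the best approximation \emph{error} itself can be matched, up to constants, for every $n$ and every right-hand side, by the usual refinement loop without any coarsening.
The only change is in the marking step, which accumulates the error indicators of earlier iterations.
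In particular, we obtain a boundary element method which is instance optimal for the true energy error and needs no regularity of the data, instance optimal finite element methods in every dimension $d\geq2$, and instance optimal wavelet methods under arbitrary hierarchical constraints on the index sets.
The proofs use neither estimator reduction, nor quasi-orthogonality, nor a bound for the cost of mesh closure.
\end{abstract}

\section{Motivation and background}
An adaptive method for an operator equation $Au=f$ decides from computed residuals which basis functions or mesh cells it will use.
Its natural competitor knows $u$ and picks the best $n$ degrees of freedom.
The error $\sigma_n(u)$ of this competitor is governed by Besov regularity, which in the presence of singularities is often much higher than the Sobolev regularity that limits uniform refinement \cite{DeV98}.
For integral equations on patchwise smooth manifolds $\Gamma$, suitable Besov-type spaces $B^\alpha_{\Psi,q}(L_p(\Gamma))$ were introduced by Dahlke and Weimar \cite{DW15}.
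Weimar \cite{We16} extended their definition and showed that, in a large range of parameters, the common wavelet bases $\Psi$ all lead to the same spaces.
Results of this kind tell us how much adaptivity \emph{could} gain.
They justify an algorithm only once it is shown to keep up with $\sigma_n(u)$, and this is the subject of the present paper.

The established answer is \emph{rate optimality}: if $\sigma_n(u)=O(n^{-s})$, then the algorithm converges with order $s$, too.
This was proved for wavelet methods in \cite{CDD01,DHS07,GHS07}, for finite elements in \cite{BDD04,St07,CKNS08}, and in an axiomatic framework in \cite{CFPP14}; see also \cite{Fe22}.
Such a statement loses information whenever $\sigma_n(u)$ does not behave like a power of $n$.
What one would really like to have is \emph{instance optimality},
\begin{equation}\label{eq:goal}
 \big\|u-u^{[N]}\big\|\leq C\,\sigma_{\lfloor cN\rfloor}(u)\qquad\text{for all } N\in\N\text{ and all } f,
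\end{equation}
where $u^{[N]}$ is the last computed approximation with at most $N$ degrees of freedom and $c,C>0$ are fixed.
For unconstrained $n$-term approximation in well-conditioned systems, bounds of this type hold for orthogonal matching pursuit \cite{Zh11,CDD17}.
If the degrees of freedom are constrained, as in a mesh, near-best approximations can be produced by coarsening \cite{BDD04}.
The loop solve--estimate--mark--refine used in practice, however, never discards anything.
For this loop, with a modified maximum marking, Diening, Kreuzer, and Stevenson \cite{DKS16} proved instance optimality (with data oscillation added to the error) for the Poisson equation and linear elements in the plane.
Their result was extended in \cite{KS16,IP21}, but the argument depends on the combinatorics of two-dimensional bisection and on a local structure of the energy.
To our knowledge, no such theorem is available in three dimensions or for a non-local operator.

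For boundary element methods on surfaces even the rate of the error is not settled.
The optimality theorems in \cite{FKMP13,Ga13} concern the weighted residual estimator, which needs additional smoothness of $f$ and is not known to be equivalent to the error.
Faermann's estimator \cite{Fa02} \emph{is} equivalent to the error for all data.
But it need not decrease under refinement, and only convergence without rates has been shown for it \cite{FFMPS14,GP22}.
Two-level estimators lead to optimal rates under a saturation assumption \cite{PRS20}.
A similar gap exists for the built-in estimator of least-squares methods \cite{FP20,Br23}.

We show that a change in the marking step removes these obstacles.
Every degree of freedom has the price one and keeps an account.
The error indicators are paid into the accounts, and a degree of freedom is activated once it and its prerequisites are paid for.
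The accounts are never reset.
As long as some competitor is much better than the current approximation, a fixed share of all payments goes to the degrees of freedom of this competitor.
These can absorb only as many units as there are of them, which bounds our total spending and leads to \eqref{eq:goal}.
For symmetric coercive problems there is a parameter-free version with
\begin{equation*}
 \big\|u-u^{[N]}\big\|_A^2\leq \frac{N}{N-Kn}\,\sigma_n(u)^2\qquad\text{whenever } N>Kn,
\end{equation*}
where errors are measured in the energy norm and $K$ does not depend on $f$.

Two ingredients are inherited from earlier work.
That a much better competitor must cover a fixed share of the indicators is the key observation of \cite{GHS07,St07}.
Moreover, for a \emph{known} function on a tree our rule reduces to Binev's form \cite{Bi18} of the tree algorithm of Binev and DeVore \cite{BD04}; see \cite{BFV23} for conforming meshes.
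Our rule may also be read as a deterministic version of sampling in proportion to the current error, as used in clustering \cite{ADK09}.
The new point is an estimate which remains valid when the indicators change arbitrarily from one step to the next.

The paper is arranged as follows.
Section~\ref{sect:index} deals with abstract index sets. It contains the marking procedure, the basic inequality (Theorem~\ref{thm:basic}), and a general criterion for instance optimality (Theorem~\ref{thm:abstract}).
Section~\ref{sect:galerkin} describes the equations, manifolds, and error indicators under consideration.
In Section~\ref{sect:main} we prove our main results, namely the instance optimality of
\begin{itemize}
 \item[1.)] wavelet methods with arbitrary constraints, with the optimal dependence on the condition number (Theorem~\ref{thm:wavelet} and Proposition~\ref{prop:sharp}),
 \item[2.)] boundary element methods, for the true error and arbitrary data (Theorem~\ref{thm:bem}), and
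 \item[3.)] standard finite element methods in every dimension $d\geq 2$, as well as least-squares methods with their built-in estimator (Theorem~\ref{thm:fem}).
\end{itemize}
Technical proofs are collected in an appendix (Section~\ref{sect:appendix}).
We stress that we count degrees of freedom and not arithmetic operations, and that we do not prove optimality of the classical marking strategies.

\textbf{Notation:} All vector spaces are real. We write $a\lesssim b$ if $a\leq Cb$ with a constant that is independent of the data, the index set, and the mesh, and $a\sim b$ if also $b\lesssim a$. For a non-negative function $g$ on a countable set and a subset $S$ we put $g(S):=\sum_{\lambda\in S}g(\lambda)$. For error indicators $\eta$, however, $\eta(S)^2:=\sum_{\lambda\in S}\eta(\lambda)^2$.

\section{Index sets and marking with memory}\label{sect:index}
In most discretizations a degree of freedom can only be used together with certain others. We encode this as follows.

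\begin{defi}
An \emph{index structure} is a countable set $\nabla$ together with finite sets $\pre{\lambda}\subseteq\nabla$, $\lambda\in\nabla$, such that
\begin{equation*}
 \lambda\in\pre{\lambda}\qquad\text{and}\qquad \pre{\nu}\subseteq\pre{\lambda}\quad\text{for all }\nu\in\pre{\lambda}.
\end{equation*}
The elements of $\pre\lambda$ are the \emph{prerequisites} of $\lambda$. A finite set $\Lambda\subseteq\nabla$ is \emph{admissible} if $\pre{\lambda}\subseteq\Lambda$ for all $\lambda\in\Lambda$.
\end{defi}

Clearly, the union of two admissible sets is admissible.

\begin{example}
For $\pre\lambda=\{\lambda\}$ every finite set is admissible, which is the setting of best $n$-term approximation.
If $\nabla$ is partially ordered and $\pre\lambda=\{\nu:\nu\preceq\lambda\}$ is finite, we obtain the finite lower sets.
This covers trees of wavelets and the multi-trees used with tensor product bases \cite{KS13}.
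Conforming meshes are treated in Section~\ref{sect:meshes}. \hfill$\square$
\end{example}

\subsection{The marking procedure}
\begin{defi}
An \emph{account} is a finitely supported function $x\colon\nabla\to[0,1]$. Its \emph{active set} is
\begin{equation*}
 \Lambda(x):=\{\lambda\in\nabla: x(\nu)=1\text{ for all }\nu\in\pre\lambda\}.
\end{equation*}
\end{defi}
The set $\Lambda(x)$ is admissible, and $\#\Lambda(x)\leq x(\nabla)$.
The following procedure takes an account $x$, a parameter $\theta\in[0,1)$, and a finitely supported probability vector $p$ on $\nabla$ with $p(\Lambda(x))=0$. Later on, $p$ will consist of the normalized squared error indicators.

\medskip
\noindent$\MARK[x,p,\theta]$. As long as $p(\Lambda(x))\leq\theta$, repeat the following steps. Then return $x$.
\begin{enumerate}[label=(\arabic*)]
 \item For every $\lambda\in\supp p\setminus\Lambda(x)$ pick any $\pi(\lambda)\in\pre\lambda$ with $x(\pi(\lambda))<1$.
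 \item For $\nu\in\nabla$ put $g(\nu):=p(\{\lambda\in\supp p\setminus\Lambda(x):\pi(\lambda)=\nu\})$.
 \item Replace $x$ by $x+\beta g$, where $\beta$ is the largest number with $x+\beta g\leq 1$.
\end{enumerate}

\begin{lemma}\label{lem:mark}
The procedure terminates. Its output $x'\geq x$ satisfies $p(\Lambda(x'))>\theta$, so that $\Lambda(x')\supsetneq\Lambda(x)$. Moreover, for every admissible set $\Lambda^*$,
\begin{equation}\label{eq:share}
 x'(\Lambda^*)-x(\Lambda^*)\geq \big(p(\Lambda^*)-\theta\big)\,\big(x'(\nabla)-x(\nabla)\big).
\end{equation}
\end{lemma}
\begin{proof}
Consider one pass and let $x$ be the current account.
The choice in (1) is possible by the definition of $\Lambda(x)$, and $0<1-\theta\leq g(\nabla)\leq1$.
Hence $0<\beta<\infty$, and at least one further index of the finite set $\bigcup_{\lambda\in\supp p}\pre\lambda$ reaches the value one. This proves termination.

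If $\lambda\in\Lambda^*$, then $\pi(\lambda)\in\pre\lambda\subseteq\Lambda^*$. Therefore
\begin{equation*}
 g(\Lambda^*)\geq p(\Lambda^*\setminus\Lambda(x))\geq p(\Lambda^*)-\theta .
\end{equation*}
Since $g\geq0$ and $g(\nabla)\leq 1$, it follows that $g(\Lambda^*)\geq(p(\Lambda^*)-\theta)\,g(\nabla)$, whatever the sign of the bracket. Multiply by $\beta$ and sum over all passes.
\end{proof}

The next inequality is the basis of everything that follows. No relation between the vectors $p_k$ is assumed.

\begin{theorem}\label{thm:basic}
Let $\theta\in[0,1)$ and $x_0:=0$. For $k=0,1,\ldots$ let $p_k$ be any finitely supported probability vector which vanishes on $\Lambda_k:=\Lambda(x_k)$, and let $x_{k+1}:=\MARK[x_k,p_k,\theta]$. Then, for every $\ell\geq1$ and every admissible set $\Lambda^*$,
\begin{equation*}
 \min_{0\leq k<\ell}p_k(\Lambda^*)\leq\theta+\frac{\#\Lambda^*}{\#\Lambda_\ell}.
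\end{equation*}
\end{theorem}
\begin{proof}
Let $\mu$ denote the minimum. We may assume that $\mu>\theta$. Summing \eqref{eq:share} over $k<\ell$ gives
\begin{equation*}
 \#\Lambda^*\geq x_\ell(\Lambda^*)\geq(\mu-\theta)\,x_\ell(\nabla)\geq(\mu-\theta)\,\#\Lambda_\ell. \qedhere
\end{equation*}
\end{proof}

\begin{remark}\label{rem:mark}
Two special cases relate $\MARK$ to known procedures.
\begin{itemize}
 \item[(i)] If $\pre\lambda=\{\lambda\}$, the output is $\min\{1,x+\beta p\}$, where $\beta$ is the smallest number for which $\{x+\beta p\geq1\}$ has $p$-mass larger than $\theta$. This is D\"orfler's bulk marking \cite{Do96}, except that the indices are sorted by $p/(1-x)$ instead of $p$.
 \item[(ii)] Let $\nabla$ be a tree, let $p$ be fixed, and let $\pi(\lambda)$ be the first unpaid index on the path from the root to $\lambda$. If $e(\nu)$ denotes the mass of the subtree rooted at $\nu$ and we start from $x=0$, then $\lambda$ becomes active when the sum of the step sizes reaches $\sum_{\nu\in\pre\lambda}1/e(\n u)$. This is the reciprocal of the modified error in \cite{Bi18}. \hfill$\square$
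\end{itemize}
\end{remark}

\subsection{A criterion for instance optimality}
We now attach to every admissible set $\Lambda$ a number $\E(\Lambda)\in[0,\infty)$, to be thought of as a squared error, and put
\begin{equation*}
 \E^*_n:=\inf\{\E(\Lambda):\Lambda\text{ admissible},\ \#\Lambda\leq n\}.
\end{equation*}

\begin{defi}\label{def:H}
Fix $C_0,C_1\geq1$, $K>0$, and $\epsilon\geq0$. We call $\E$ \emph{quasi-monotone} if
\begin{equation}\label{H1}\tag{H1}
 \E(\Lambda')\leq C_0\,\E(\Lambda)\qquad\text{for all admissible }\Lambda\subseteq\Lambda'.
\end{equation}
A finitely supported probability vector $p$ which vanishes on the admissible set $\Lambda$ is an \emph{error distribution} for $\Lambda$ if
\begin{equation}\label{H2}\tag{H2}
 \E(\Lambda)\leq C_1\,\E(\Lambda')+K\,\big(p(\Lambda')+\epsilon\big)\,\E(\Lambda)\qquad\text{for all admissible }\Lambda'\supseteq\Lambda.
\end{equation}
\end{defi}

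Condition \eqref{H2} says that a large improvement is impossible without covering some of the mass of $p$. It does \emph{not} say that covering mass leads to any improvement. The number $\epsilon$ allows for inexact computations.
We assume that an error distribution is available whenever $\E(\Lambda)>0$, and consider the following algorithm.

\medskip
\noindent$\ADAPT[\theta]$. Put $x_0:=0$. For $k=0,1,\ldots$ let $\Lambda_k:=\Lambda(x_k)$ and stop if $\E(\Lambda_k)=0$. Otherwise compute an error distribution $p_k$ for $\Lambda_k$ and put $x_{k+1}:=\MARK[x_k,p_k,\theta]$.
\medskip

The sets $\Lambda_k$ increase strictly. For $N\in\N$ let $\Lambda^{[N]}$ be the last of them with at most $N$ elements.

\begin{theorem}\label{thm:abstract}
Let $\E$ be quasi-monotone. Then, for all $n\in\N_0$ and all $k$ with $\E(\Lambda_k)>0$,
\begin{equation}\label{eq:step}
 \Big(1-K\Big(\theta+\epsilon+\frac{n}{\#\Lambda_{k+1}}\Big)\Big)\,\E(\Lambda_k)\leq C_0^2C_1\,\E_n^*.
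\end{equation}
Consequently, for all $n\in\N_0$ and $N\in\N$ with $K(\theta+\epsilon+n/N)<1$,
\begin{equation}\label{eq:budget}
 \E(\Lambda^{[N]})\leq\frac{C_0^2C_1}{1-K(\theta+\epsilon+n/N)}\,\E^*_n .
\end{equation}
In particular, if $\delta:=1-K(\theta+\epsilon)>0$, then $\E(\Lambda^{[N]})\leq 2C_0^2C_1\delta^{-1}\E^*_{\lfloor \delta N/(2K)\rfloor}$ for all $N\in\N$.
\end{theorem}
\begin{proof}
Let $b$ denote the outer bracket in \eqref{eq:step}. We may assume that $b>0$.
Let $\Lambda^*$ be admissible with $\#\Lambda^*\leq n$.
By Theorem~\ref{thm:basic} there is $i\leq k$ with $p_i(\Lambda^*)\leq\theta+n/\#\Lambda_{k+1}$.
The set $\Lambda':=\Lambda_i\cup\Lambda^*$ is admissible, and $p_i(\Lambda')=p_i(\Lambda^*)$ because $p_i$ vanishes on $\Lambda_i$.
Hence \eqref{H2} and \eqref{H1} yield
\begin{equation*}
 b\,\E(\Lambda_i)\leq C_1\,\E(\Lambda')\leq C_0C_1\,\E(\Lambda^*).
\end{equation*}
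Since $\E(\Lambda_k)\leq C_0\,\E(\Lambda_i)$, taking the infimum over $\Lambda^*$ proves \eqref{eq:step}.
If $\Lambda^{[N]}=\Lambda_k$, then either $\E(\Lambda_k)=0$ or $\#\Lambda_{k+1}>N$. This gives \eqref{eq:budget}, and the last claim is a special case.
\end{proof}

The choice $\theta=0$ requires no knowledge of $K$. A positive $\theta$ makes the steps larger. If this leads to geometric convergence, the total size of all discrete problems is controlled as well.

\begin{corollary}\label{cor:work}
In Theorem~\ref{thm:abstract} let $\delta>0$, and put $c:=\delta/(3C_0^2C_1)$ and $n(y):=\inf\{\#\Lambda:\Lambda\text{ admissible},\ \E(\Lambda)\leq y\}$.
Assume that $\E(\Lambda_{k+j})\leq C_2\,q^j\,\E(\Lambda_k)$ for some $q\in(0,1)$ and all $j,k$. Then, whenever $\E(\Lambda_\ell)>0$,
\begin{equation*}
 \sum_{k=0}^{\ell+1}\#\Lambda_k\leq\frac{2K}{\delta}\sum_{j=0}^{\ell}n\big(c\,C_2^{-1}q^{-j}\,\E(\Lambda_\ell)\big).
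\end{equation*}
\end{corollary}
\begin{proof}
Let $k\leq\ell$ and $n:=n(c\,\E(\Lambda_k))$. If $\#\Lambda_{k+1}\geq2Kn/\delta$, then \eqref{eq:step} would give $\E(\Lambda_k)\leq\frac23\E(\Lambda_k)$, which is impossible. Now use $\E(\Lambda_{\ell-j})\geq C_2^{-1}q^{-j}\E(\Lambda_\ell)$ and sum.
\end{proof}

If $\E_n^*\lesssim(n+1)^{-2s}$, the right-hand side is $\lesssim\E(\Lambda_\ell)^{-1/(2s)}$, which is the usual bound for the cumulative cost.
We conclude this section by showing that Theorem~\ref{thm:abstract} fails for classical bulk marking, however small the parameter is.

\begin{example}\label{ex:doerfler}
Fix $\theta\in(0,1)$, let $m$ be so large that $\theta-1/m>m^{-2}$, and put $M:=2m^2$.
Let $\nabla$ be a disjoint union of finite chains, whose initial segments are the sets $\pre\lambda$. We take one chain of length $M$ and mass $\theta-1/m$, then $m$ chains of length $M$ and mass $m^{-2}$ each, and finally $M$ chains of length one and mass $(1-\theta)/M$ each.
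Let $\E(\Lambda)$ be the total mass of the chains not contained in $\Lambda$, and let $p$ put the mass of each such chain, divided by $\E(\Lambda)$, on its first missing index.
Then \eqref{H1} and \eqref{H2} hold with $C_0=C_1=K=1$ and $\epsilon=0$.

Classical bulk marking adds a smallest set of $p$-mass at least $\theta$. During the first $M-1$ steps this set consists of the next indices of the $m+1$ long chains. So $(m+1)(M-1)$ indices are spent while $\E$ remains equal to one. But the first chain and the short chains form an admissible set with $2M$ elements and $\E=1/m$. Now let $m\to\infty$. \hfill$\square$
\end{example}

\section{Galerkin schemes and error indicators}\label{sect:galerkin}
\subsection{Operator equations and their discretization}\label{sect:operators}
Let $X$ be a Hilbert space. For admissible $\Lambda$ let $X_\Lambda\subseteq X$ be finite-dimensional subspaces which increase with $\Lambda$ and have dense union.
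For $r\in X'$ we write $\norm{r}_{X_\Lambda'}$ for the norm of the restriction of $r$ to $X_\Lambda$.
Let $A\colon X\to X'$ be a possibly non-linear operator such that, for some $L,\gamma>0$,
\begin{enumerate}[label=(A\arabic*),ref=A\arabic*]
 \item\label{A1} $\norm{Av-Aw}_{X'}\leq L\norm{v-w}$ for all $v,w\in X$,
 \item\label{A2} $\norm{Av-Aw}_{X_\Lambda'}\geq\gamma\norm{v-w}$ for all admissible $\Lambda$ and all $v,w\in X_\Lambda$.
\end{enumerate}
We assume that $Au=f$ has a solution $u$, and that there are Galerkin solutions $u_\Lambda\in X_\Lambda$, i.e., that the residual $r_\Lambda:=f-Au_\Lambda$ vanishes on $X_\Lambda$.
All this holds for Lipschitz continuous, strongly monotone operators, and for invertible linear operators with a uniform discrete inf-sup condition.
We speak of the \emph{symmetric case} if $A$ is linear, symmetric, and coercive and $X$ carries the energy norm $\norm{v}_A:=\langle Av,v\rangle^{1/2}$.

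Our benchmark is
\begin{equation*}
 \sigma_n(u):=\inf\{\dist(u,X_\Lambda):\Lambda\text{ admissible},\ \#\Lambda\leq n\},
\end{equation*}
and we abbreviate $u^{[N]}:=u_{\Lambda^{[N]}}$.
For every $\Lambda$ we need finitely supported indicators $\eta_\Lambda\colon\nabla\to[0,\infty)$ which vanish on $\Lambda$ and satisfy, with fixed constants,
\begin{align}
 \norm{r_\Lambda}_{X_{\Lambda'}'}^2&\leq C_{\rm up}\big(\eta_\Lambda(\Lambda')^2+\epsilon\,\eta_\Lambda(\nabla)^2\big)\qquad\text{for all admissible }\Lambda'\supseteq\Lambda,\label{E1}\tag{E1}\\
 \eta_\Lambda(\nabla)^2&\leq C_{\rm low}\norm{r_\Lambda}_{X'}^2.\label{E2}\tag{E2}
\end{align}

\begin{prop}\label{prop:galerkin}
Under these assumptions put $\E(\Lambda):=\norm{u-u_\Lambda}^2$. Then $\eta_\Lambda(\nabla)=0$ if and only if $\E(\Lambda)=0$. Moreover, \eqref{H1} holds, $\E_n^*\leq C_0\,\sigma_n(u)^2$, and $p(\lambda):=\eta_\Lambda(\lambda)^2/\eta_\Lambda(\nabla)^2$ is an error distribution for $\Lambda$, where
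\begin{equation*}
 C_0=(1+L/\gamma)^2,\qquad C_1=2,\qquad K=2\,C_{\rm up}C_{\rm low}L^2/\gamma^2 .
\end{equation*}
In the symmetric case one can take $C_0=C_1=1$ and $K=C_{\rm up}C_{\rm low}$.
\end{prop}
\begin{proof}
For $v\in X_\Lambda$ we have $\gamma\norm{u_\Lambda-v}\leq\norm{Au-Av}_{X_\Lambda'}\leq L\norm{u-v}$.
Thus $\E(\Lambda)\leq C_0\dist(u,X_\Lambda)^2$, which gives \eqref{H1} and the bound for $\E_n^*$.
For $\Lambda'\supseteq\Lambda$, (\ref{A2}) yields
\begin{equation*}
 \gamma\norm{u_{\Lambda'}-u_\Lambda}\leq\norm{r_\Lambda}_{X_{\Lambda'}'}.
\end{equation*}
If $\eta_\Lambda$ vanishes, then $u_{\Lambda'}=u_\Lambda$ for all such $\Lambda'$ by \eqref{E1}, and $u_\Lambda=u$ by density. The converse follows from \eqref{E2}.
In the remaining case \eqref{E1}, \eqref{E2}, and (\ref{A1}) give
\begin{equation*}
 \norm{u_{\Lambda'}-u_\Lambda}^2\leq C_{\rm up}C_{\rm low}\frac{L^2}{\gamma^2}\,\big(p(\Lambda')+\epsilon\big)\,\E(\Lambda).
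\end{equation*}
Now \eqref{H2} follows from $\E(\Lambda)\leq2\E(\Lambda')+2\norm{u_{\Lambda'}-u_\Lambda}^2$.
In the symmetric case $L=\gamma=1$, $u_\Lambda$ is the orthogonal projection of $u$, and $\E(\Lambda)=\E(\Lambda')+\norm{u_{\Lambda'}-u_\Lambda}_A^2$.
\end{proof}

\subsection{Manifolds and meshes}\label{sect:meshes}
Let $\Gamma$ be a compact, connected Lipschitz manifold of dimension $d\geq2$, with or without boundary, which is the bi-Lipschitz image of a finite simplicial complex.
We equip $\Gamma$ with its geodesic distance $\rho_\Gamma$ and its surface measure.
This covers polyhedral Lipschitz domains, their boundaries, screens, and (after subdividing the patches) the patchwise smooth manifolds of \cite{We16}.
The images of the $d$-simplices form the initial mesh $\T_0$. Polynomials and bisections always refer to the flat simplices.

Fix a bisection rule and let $\nabla$ consist of the elements of $\T_0$ and all their descendants.
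A mesh $\T$ is determined by the set $\Lambda_\T\subset\nabla$ of simplices which were bisected in order to create it, and $\#\Lambda_\T=\#\T-\#\T_0$.
We assume the following.
\begin{enumerate}[label=(G\arabic*),ref=G\arabic*]
 \item\label{G1} The conforming meshes are uniformly shape regular. In particular, touching elements have comparable diameters and boundedly many elements share a vertex.
 \item\label{G2} For every $T\in\nabla$ there is a coarsest conforming mesh in which $T$ has been bisected. The overlay of two conforming meshes is conforming.
\end{enumerate}
These are standard properties of newest vertex bisection of a suitably labelled initial mesh, on surfaces as well as on domains of any dimension; see \cite{BDD04,St08,CKNS08,KPP13}.

Let $\pre T$ be the set $\Lambda_\T$ of the coarsest mesh in (\ref{G2}). By minimality this defines an index structure. The overlay corresponds to the union of index sets, so the admissible sets are exactly the sets $\Lambda_\T$ with conforming $\T$.
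From now on all meshes are conforming, and we use $\T$ and $\Lambda_\T$ interchangeably as subscripts.
If $\T'$ refines $\T$, then
\begin{equation}\label{eq:refined}
 \T\cap\Lambda_\T=\emptyset\qquad\text{and}\qquad\T\cap\Lambda_{\T'}=\T\setminus\T'.
\end{equation}

\subsection{Localized residual norms}\label{sect:indicators}
For a vertex $z$ of $\T$ let $\omega_z$ be the union of the elements containing $z$, let $h_z:=\diam\omega_z$, and let $\varphi_z$ be the hat function of $z$. We consider operators of order $2t$ with $-1<t\leq1$.

\emph{Negative order.} Let $t=-s$ with $0<s<1$. For $\omega\subseteq\Gamma$ put
\begin{equation*}
 |g|_{s,\omega}^2:=\int_\omega\int_\omega\frac{|g(x)-g(y)|^2}{\rho_\Gamma(x,y)^{d+2s}}\,dx\,dy,\qquad \norm{g}_{H^s(\Gamma)}^2:=\norm{g}_{L_2(\Gamma)}^2+|g|_{s,\Gamma}^2 .
\end{equation*}
Let $X:=H^s(\Gamma)'$, so that $X'=H^s(\Gamma)$, and let $X_\T$ consist of all (discontinuous) piecewise polynomials of degree at most $m\geq0$. We use Faermann's indicators \cite{Fa02},
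\begin{equation*}
 \eta_z:=|r_\T|_{s,\omega_z}.
\end{equation*}

\emph{Non-negative order.} For $0\leq t\leq1$ let $X:=[L_2(\Gamma),H_0^1(\Gamma)]_t$, where $H_0^1(\Gamma)=H^1(\Gamma)$ if $\Gamma$ is closed. Let $X_\T$ consist of the continuous piecewise polynomials of degree at most $m\geq1$ which vanish on $\partial\Gamma$.
With $H_z:=\{v\in H_0^1(\Gamma):\supp v\subseteq\omega_z\}$ and $Y_z:=[L_2(\omega_z),H_z]_t$ we use the local dual norms (compare \cite{CDN12} for $t=1$)
\begin{equation*}
 \eta_z:=\sup\{\langle r_\T,v\rangle:\norm{v}_{Y_z}\leq1\}.
\end{equation*}

In both cases we put $\eta_\T(T)^2:=\sum_{z\in T}\eta_z^2$ for $T\in\T$, where $z$ runs over the vertices of $T$, and $\eta_\T:=0$ on $\nabla\setminus\T$.

\begin{lemma}\label{lem:indicators}
These indicators satisfy \eqref{E1} with $\epsilon=0$, as well as \eqref{E2}. The constants depend only on $\Gamma$, $\T_0$, the bisection rule, $m$, and $t$.
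\end{lemma}

Estimates of this type go back to \cite{Fa02,Ga13,St07}. A proof in the present generality is given in Section~\ref{sect:proofs}.

\section{Instance optimality of adaptive algorithms}\label{sect:main}
\subsection{Wavelet methods}
Let $(\psi_\lambda)_{\lambda\in\nabla}$ be a Riesz basis of $X$, that is,
\begin{equation*}
 a\norm{\mathbf c}_{\ell_2}^2\leq\Big\|\sum_{\lambda}c_\lambda\psi_\lambda\Big\|^2\leq b\norm{\mathbf c}_{\ell_2}^2,\qquad \kappa:=b/a,
\end{equation*}
and its span is dense. In the symmetric case $\kappa$ can be taken to be the condition number of the stiffness matrix.
Fix \emph{any} index structure on $\nabla$ and put $X_\Lambda:=\operatorname{span}\{\psi_\lambda:\lambda\in\Lambda\}$.

The vector $\mathbf r:=(\langle r_\Lambda,\psi_\lambda\rangle)_{\lambda\in\nabla}$ vanishes on $\Lambda$, but in general it is infinite. As in \cite{GHS07} we work with an approximation.
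For a fixed $\omega\in[0,1)$ let $\tilde{\mathbf r}$ be finitely supported in $\nabla\setminus\Lambda$ with
\begin{equation}\label{eq:tolerance}
 \norm{\mathbf r-\tilde{\mathbf r}}_{\ell_2}\leq\omega\norm{\tilde{\mathbf r}}_{\ell_2},
\end{equation}
and put $\eta_\Lambda(\lambda):=|\tilde r_\lambda|$. The tolerance may also absorb the error of an iterative solver.

\begin{theorem}\label{thm:wavelet}
Let $A$ be as in Section~\ref{sect:operators}. If $\theta+\omega$ is below a positive threshold, then $\ADAPT[\theta]$ satisfies \eqref{eq:goal}. The threshold and the constants depend only on $\kappa$ and $L/\gamma$.

In the symmetric case put $K:=\kappa(1+\omega)/(1-\omega)^2$. Then
\begin{equation*}
 \big\|u-u^{[N]}\big\|_A^2\leq\frac{\sigma_n(u)^2}{1-K(\theta+\omega+n/N)}
\end{equation*}
whenever the denominator is positive. If in addition $\omega<\sqrt\theta$, every step multiplies the squared error by at most $1-\kappa^{-1}(\sqrt\theta-\omega)^2(1+\omega)^{-2}$.
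\end{theorem}
\begin{proof}
\emph{Step 1.} By duality, the Riesz bounds give
\begin{equation}\label{eq:dualriesz}
 a\norm{r_\Lambda}_{X_{\Lambda'}'}^2\leq\norm{\mathbf r|_{\Lambda'}}_{\ell_2}^2\leq b\norm{r_\Lambda}_{X_{\Lambda'}'}^2,
\end{equation}
and the same holds with $X$ and $\nabla$ in place of $X_{\Lambda'}$ and $\Lambda'$. From \eqref{eq:tolerance} we obtain $\eta_\Lambda(\nabla)\leq(1-\omega)^{-1}\norm{\mathbf r}_{\ell_2}$ and
\begin{equation*}
 \norm{\mathbf r|_{\Lambda'}}_{\ell_2}^2\leq\big(\eta_\Lambda(\Lambda')+\omega\,\eta_\Lambda(\nabla)\big)^2\leq(1+\omega)\big(\eta_\Lambda(\Lambda')^2+\omega\,\eta_\Lambda(\nabla)^2\big).
\end{equation*}
So \eqref{E1} and \eqref{E2} hold with $\epsilon=\omega$, $C_{\rm up}=(1+\omega)/a$, and $C_{\rm low}=b/(1-\omega)^2$. Both error bounds now follow from Proposition~\ref{prop:galerkin} and Theorem~\ref{thm:abstract}.

\emph{Step 2.} Let $\Lambda=\Lambda_k$ and $\Lambda'=\Lambda_{k+1}$. By Lemma~\ref{lem:mark} we have $\eta_\Lambda(\Lambda')\geq\sqrt\theta\,\eta_\Lambda(\nabla)$, and hence
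\begin{equation*}
 \norm{\mathbf r|_{\Lambda'}}_{\ell_2}\geq(\sqrt\theta-\omega)\norm{\tilde{\mathbf r}}_{\ell_2}\geq\frac{\sqrt\theta-\omega}{1+\omega}\norm{\mathbf r}_{\ell_2}.
\end{equation*}
In the symmetric case $\E(\Lambda)-\E(\Lambda')=\norm{r_\Lambda}_{X_{\Lambda'}'}^2$ and $\E(\Lambda)=\norm{r_\Lambda}_{X'}^2$. Thus \eqref{eq:dualriesz} yields the stated reduction.
\end{proof}

For $0\leq\omega<\sqrt\theta$ with $K(\theta+\omega)<1$, Corollary~\ref{cor:work} therefore applies in the symmetric case.
Every boundedly invertible linear operator can be reduced to this case by passing to the normal equations in wavelet coordinates \cite{CDD02}.

With $\theta=\omega=0$, a finite system whose solution has $n$ non-zero entries is solved exactly with at most $\lfloor\kappa n\rfloor+1$ indices. The factor $\kappa$ cannot be improved by more than a constant, as the next result shows. Its proof can be found in Section~\ref{sect:proofs}.

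\begin{prop}\label{prop:sharp}
Consider a deterministic rule which, for symmetric positive definite systems $\mathbf A\mathbf u=\mathbf f$, produces sets $\emptyset=\Lambda_0\subseteq\Lambda_1\subseteq\ldots$, where $\Lambda_{k+1}$ is chosen using only $\mathbf f$ and the columns of $\mathbf A$ with index in $\Lambda_k$.
For all integers $j\geq2$ and $n\geq1$ there is a system with condition number at most $4j$ whose solution has $n$ non-zero entries and satisfies
\begin{equation*}
 \norm{\mathbf u-\mathbf u_{\Lambda_k}}_{\mathbf A}^2\geq\tfrac12\norm{\mathbf u}_{\mathbf A}^2\qquad\text{whenever }\#\Lambda_k\leq(j-1)n.
\end{equation*}
\end{prop}

Let us return to Besov-type spaces. For a biorthogonal wavelet basis $\Psi$ on $\Gamma$ as in \cite{We16}, the space $B^\alpha_{\Psi,p}(L_p(\Gamma))$ consists of all $u\in L_2(\Gamma)$ for which the numbers $2^{j(\alpha+d[1/2-1/p])}\langle u,\tilde\psi_{j,\xi}\rangle$ are $p$-summable. The errors of the algorithm characterize these spaces along the adaptivity scale.

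\begin{corollary}
Let $t\geq0$ and $X=B^t_{\Psi,2}(L_2(\Gamma))$. In Theorem~\ref{thm:wavelet} use the basis $(2^{-jt}\psi_{j,\xi})$ without constraints, and let $\theta+\omega$ be below the threshold. Then, for $\alpha>0$ and $1/\tau=\alpha/d+1/2$,
\begin{equation*}
 u\in B^{t+\alpha}_{\Psi,\tau}(L_\tau(\Gamma))\qquad\text{if and only if}\qquad\sum_{N=1}^\infty\frac1N\Big(N^{\alpha/d}\big\|u-u^{[N]}\big\|\Big)^\tau<\infty .
\end{equation*}
\end{corollary}
\begin{proof}
The left-hand side means that the coefficients of $u$ in the rescaled basis belong to $\ell_\tau$. By Stechkin's theorem \cite{DeV98} this is equivalent to $\sum_N N^{-1}(N^{\alpha/d}\sigma_N(u))^\tau<\infty$. It remains to note that $\sigma_N(u)\leq\|u-u^{[N]}\|\leq C\sigma_{\lfloor cN\rfloor}(u)$.
\end{proof}

\subsection{Boundary element methods}
In the setting of Sections~\ref{sect:meshes} and~\ref{sect:indicators} the algorithm $\ADAPT[\theta]$ solves the Galerkin problem on the current mesh, evaluates the indicators, updates the accounts, and bisects the simplices which have become active. The benchmark is
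\begin{equation*}
 \sigma_n(u)=\min\{\norm{u-v}: v\in X_{\T^*},\ \T^*\text{ conforming},\ \#\T^*-\#\T_0\leq n\},
\end{equation*}
and $u^{[N]}$ is the Galerkin solution on the last computed mesh with at most $\#\T_0+N$ elements.

\begin{theorem}\label{thm:bem}
Let $-1<t\leq1$, let $X$, $X_\T$, and the indicators be as in Section~\ref{sect:indicators}, and let $A$ be as in Section~\ref{sect:operators}.
There are $\theta_0,c,C>0$, depending only on $\Gamma$, $\T_0$, the bisection rule, $m$, $t$, and $L/\gamma$, such that for every $\theta\in[0,\theta_0]$, every $f\in X'$, and every $N\in\N$ the algorithm $\ADAPT[\theta]$ satisfies
\begin{equation*}
 \big\|u-u^{[N]}\big\|\leq C\,\sigma_{\lfloor cN\rfloor}(u).
\end{equation*}
If $A$ is linear, symmetric, and coercive, if errors are measured in the energy norm, and if $\theta=0$, then there is a constant $K$, independent of $f$, such that
\begin{equation*}
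 \big\|u-u^{[N]}\big\|_A^2\leq\frac{N}{N-Kn}\,\sigma_n(u)^2\qquad\text{for all }n\in\N_0\text{ and }N>Kn.
\end{equation*}
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:indicators} and Proposition~\ref{prop:galerkin}, the assumptions of Theorem~\ref{thm:abstract} hold with $\epsilon=0$. Taking $\theta_0:=1/(2K)$ gives the first claim.
Passing to the equivalent energy norm only changes the constants in \eqref{E1} and \eqref{E2}. Then $C_0=C_1=1$, and the second claim is \eqref{eq:budget}.
\end{proof}

\begin{example}
The single layer operator of the Laplacian on a Lipschitz surface or screen in $\R^3$ is symmetric and coercive with $t=-1/2$; see \cite{McL00}.
So the method driven by Faermann's explicit indicators is instance optimal for every $f\in H^{1/2}(\Gamma)$. In particular, its energy error decays with the best rate that any sequence of bisection meshes can achieve. No oscillation term and no saturation assumption occur.
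The case $t=1/2$ covers the (stabilized) hypersingular operator, and $t=1$ covers second order elliptic problems with data in $H^{-1}$. \hfill$\square$
\end{example}

\begin{remark}
We add three observations on the realization.
\begin{itemize}
 \item[(i)] The indicators need only be known up to uniform constant factors, because \eqref{E1} and \eqref{E2} are stable under such changes.
 \item[(ii)] One may use the simple rule from Remark~\ref{rem:mark}(i), in which each element pays only for itself, and restore conformity afterwards in the usual way. Let $P_\ell$ be the set of simplices paid for in the first $\ell$ steps. The closure estimate of \cite{BDD04,St08,KPP13} states that $\#\T_\ell-\#\T_0\leq C_{\rm cl}\#P_\ell$. Hence Theorem~\ref{thm:basic}, applied with $\pre T=\{T\}$, gives $\min_{k<\ell}p_k(\Lambda^*)\leq\theta+C_{\rm cl}\#\Lambda^*/\#\Lambda_{\T_\ell}$. So Theorem~\ref{thm:abstract} and its consequences remain true with $C_{\rm cl}\,n/N$ in place of $n/N$.
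 \item[(iii)] Theorem~\ref{thm:bem} bounds the size of every mesh that occurs, but not the number of steps. For arbitrary data a fixed error reduction per step is impossible, since the error may be concentrated many generations below the current mesh. \hfill$\square$
\end{itemize}
\end{remark}

\subsection{Finite element methods}
Finally, we show that the estimators of the existing theory lead to instance optimality as well.
For $\mathcal S\subseteq\T$ put $\NN^0(\mathcal S):=\mathcal S$, and let $\NN^{j+1}(\mathcal S)$ consist of all elements of $\T$ which touch an element of $\NN^j(\mathcal S)$.
Fix $j\in\N_0$. Suppose that we are given indicators $\eta_\T(T)$, $T\in\T$, and numbers $D(\T,\T')\geq0$ such that, for all refinements $\T'$ of $\T$,
\begin{enumerate}[label=(R\arabic*),ref=R\arabic*]
 \item\label{R1} $\eta_\T(\T\cap\T')\leq\eta_{\T'}(\T')+C_{\rm st}\,D(\T,\T')$,
 \item\label{R2} $D(\T,\T')\leq C_{\rm dr}\,\eta_\T(\NN^j(\T\setminus\T'))$,
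 \item\label{R3} $\eta_{\T'}(\T')\leq C_{\rm mon}\,\eta_\T(\T)$.
\end{enumerate}
In the language of \cite{CFPP14} these are stability, a local form of discrete reliability, and quasi-monotonicity.

\begin{prop}\label{prop:axioms}
Assume (\ref{R1})--(\ref{R3}). Put $\E(\Lambda_\T):=\eta_\T(\T)^2$, and let $p$ be the probability vector on $\T$ which is proportional to $T\mapsto\eta_\T(\NN^j(\{T\}))^2$. Then \eqref{H1} and \eqref{H2} hold with $\epsilon=0$. Hence there are $\theta_0,c,C>0$ such that $\ADAPT[\theta]$ with $0\leq\theta\leq\theta_0$ satisfies $\E(\Lambda^{[N]})\leq C\,\E^*_{\lfloor cN\rfloor}$ for all $N\in\N$.
\end{prop}
\begin{proof}
Condition \eqref{H1} is (\ref{R3}). Let $\RR:=\T\setminus\T'$. By (\ref{R1}) and (\ref{R2}),
\begin{equation*}
 \eta_\T(\T)\leq\eta_\T(\RR)+\eta_\T(\T\cap\T')\leq\eta_{\T'}(\T')+(1+C_{\rm st}C_{\rm dr})\,\eta_\T(\NN^j(\RR)).
\end{equation*}
By (\ref{G1}), every element lies in at most $M_j$ of the sets $\NN^j(\{T\})$, with $M_j$ independent of $\T$. Therefore
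\begin{equation*}
 \eta_\T(\NN^j(\RR))^2\leq\sum_{T\in\RR}\eta_\T(\NN^j(\{T\}))^2\leq M_j\,p(\RR)\,\eta_\T(\T)^2 .
\end{equation*}
Since $p(\RR)=p(\Lambda_{\T'})$ by \eqref{eq:refined}, we obtain \eqref{H2} with $C_1=2$ and $K=2M_j(1+C_{\rm st}C_{\rm dr})^2$. Now apply Theorem~\ref{thm:abstract}.
\end{proof}

Let $\Omega\subset\R^d$ be a bounded polyhedral Lipschitz domain, let $f\in L_2(\Omega)$, and let $u\in H_0^1(\Omega)$ solve $-\Delta u=f$. Let $S_\T\subset H_0^1(\Omega)$ be the Lagrange space of degree $m\geq1$. We consider two methods.

The \emph{standard method} uses the Galerkin solution $u_\T\in S_\T$ and, with $h_T:=|T|^{1/d}$,
\begin{equation*}
 \eta_\T(T)^2:=h_T^2\norm{f+\Delta u_\T}_{L_2(T)}^2+h_T\norm{[\partial_nu_\T]}_{L_2(\partial T\cap\Omega)}^2 .
\end{equation*}
Its total error is $\operatorname{err}(\T)^2:=\norm{\nabla(u-u_\T)}_{L_2(\Omega)}^2+\osc(\T)^2$, where $\osc(\T)^2$ is the sum over $T\in\T$ of $h_T^2$ times the squared $L_2(T)$-distance of $f$ from the polynomials of degree less than $m$.

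The \emph{least-squares method} works in $W:=H_0^1(\Omega)\times H(\dive;\Omega)$ with the operator $\mathcal L(v,\tau):=(\tau-\nabla v,\dive\tau)$ and $F:=(0,-f)$. It minimizes $\norm{F-\mathcal Lw}_{L_2(\Omega)}$ over $W_\T:=S_\T\times RT_{m-1}(\T)$, where $RT_{m-1}$ denotes Raviart--Thomas elements. For the minimizer $w_\T$ we put
\begin{equation*}
 \eta_\T(T):=\norm{F-\mathcal Lw_\T}_{L_2(T)}\qquad\text{and}\qquad\operatorname{err}(\T):=\norm{(u,\nabla u)-w_\T}_W .
\end{equation*}

\begin{theorem}\label{thm:fem}
Consider the standard method with $d\geq2$ and $j=0$, or the least-squares method with $d\in\{2,3\}$ and $j=1$, and choose $p$ as in Proposition~\ref{prop:axioms}. There are $\theta_0,c,C>0$, independent of $f$, such that for $0\leq\theta\leq\theta_0$ and all $N\in\N$ the last mesh $\T$ of $\ADAPT[\theta]$ with $\#\T-\#\T_0\leq N$ satisfies
\begin{equation*}
 \operatorname{err}(\T)\leq C\,\min\{\operatorname{err}(\T^*):\T^*\text{ conforming},\ \#\T^*-\#\T_0\leq cN\}.
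\end{equation*}
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:axioms} it suffices to verify (\ref{R1})--(\ref{R3}) and $\eta_\T(\T)\sim\operatorname{err}(\T)$.

\emph{Step 1 (standard method).} Put $D(\T,\T'):=\norm{\nabla(u_{\T'}-u_\T)}_{L_2(\Omega)}$. The equivalence $\eta_\T(\T)\sim\operatorname{err}(\T)$, the perturbation estimate (\ref{R1}), and the localized upper bound (\ref{R2}) with $j=0$ are proved for all $d$ and $m$ in \cite{CKNS08}; see also \cite[Sect.~5]{CFPP14}. Since both parts of $\operatorname{err}$ decrease under refinement, (\ref{R3}) follows from the equivalence.

\emph{Step 2 (least-squares method).} By \cite{CLMM94} we have $\norm{\mathcal Lw}_{L_2(\Omega)}\sim\norm{w}_W$, so that $\eta_\T(\T)\sim\operatorname{err}(\T)$. Put $w:=w_{\T'}-w_\T$ and $D:=\norm{\mathcal Lw}_{L_2(\Omega)}$. Then (\ref{R1}) is the triangle inequality and (\ref{R3}) holds with constant one.

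By \cite{SZ90} and \cite[Sect.~3]{EGSV22} there are uniformly bounded linear maps $\Pi\colon W\to W_\T$ with the following property: a function is reproduced on $T$ if it belongs to the local shape function space on every element which touches $T$. Hence $w-\Pi w$ vanishes outside $\NN^1(\T\setminus\T')$. The orthogonality relations of the two minimizers give
\begin{equation*}
 D^2=(F-\mathcal Lw_\T,\mathcal Lw)_{L_2}=(F-\mathcal Lw_\T,\mathcal L(w-\Pi w))_{L_2}\lesssim\eta_\T(\NN^1(\T\setminus\T'))\,D,
\end{equation*}
which is (\ref{R2}).
\end{proof}

\begin{remark}
For the standard method and $\theta>0$, the elements refined in each step satisfy D\"orfler's criterion by Lemma~\ref{lem:mark}. So the contraction theorem of \cite{CKNS08} remains valid and Corollary~\ref{cor:work} applies. Instance optimality is thus obtained without giving up linear convergence. \hfill$\square$
\end{remark}

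\section{Appendix}\label{sect:appendix}
\subsection{Auxiliary assertions}
We need three elementary properties of the Slobodeckij seminorm. The notation is that of Section~\ref{sect:indicators}.

\begin{lemma}\label{lem:aux}
Let $0<s<1$.
\begin{itemize}
 \item[(i)] Let $\omega\subseteq\Gamma$ be measurable and $h>0$. If $\varphi$ vanishes outside $\omega$, is bounded by one, and has Lipschitz constant at most $1/h$, then
 \begin{equation*}
  |\varphi g|_{s,\Gamma}^2\lesssim|g|_{s,\omega}^2+h^{-2s}\norm{g}_{L_2(\omega)}^2 .
 \end{equation*}
 \item[(ii)] If $w_z$ vanishes outside $\omega_z$ for every vertex $z$ of $\T$, then
 \begin{equation*}
  \Big\|\sum_zw_z\Big\|_{H^s(\Gamma)}^2\leq2(d+1)\sum_z\norm{w_z}_{H^s(\Gamma)}^2 .
 \end{equation*}
 \item[(iii)] If $\int_{\omega_z}g=0$, then $\norm{g}_{L_2(\omega_z)}^2\lesssim h_z^{2s}\,|g|_{s,\omega_z}^2$.
\end{itemize}
\end{lemma}
\begin{proof}
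(i) By symmetry it suffices to integrate over $x\in\omega$ and $y\in\Gamma$. There
\begin{equation*}
 |(\varphi g)(x)-(\varphi g)(y)|\leq|\varphi(x)-\varphi(y)|\,|g(x)|+\mathbf 1_\omega(y)\,|g(x)-g(y)| .
\end{equation*}
The second term contributes $|g|_{s,\omega}^2$. Balls of radius $R$ have measure $\lesssim R^d$, so summation over dyadic annuli gives
\begin{equation*}
 \int_\Gamma\frac{\min\{2,\rho_\Gamma(x,y)/h\}^2}{\rho_\Gamma(x,y)^{d+2s}}\,dy\lesssim h^{-2s}.
\end{equation*}
This bounds the contribution of the first term.

(ii) Almost every point lies in exactly $d+1$ of the sets $\omega_z$. So for almost all $(x,y)$ at most $2(d+1)$ of the differences $w_z(x)-w_z(y)$ are non-zero, and the Cauchy--Schwarz inequality applies.

(iii) We have $2|\omega_z|\norm{g}_{L_2(\omega_z)}^2=\int_{\omega_z}\int_{\omega_z}|g(x)-g(y)|^2\,dx\,dy\leq h_z^{d+2s}|g|_{s,\omega_z}^2$, and $|\omega_z|\sim h_z^d$.
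\end{proof}

\subsection{Proofs}\label{sect:proofs}
\begin{proof}[Proof (of Lemma~\ref{lem:indicators})]
Let $\T'$ refine $\T$. Put $r:=r_\T$ and $\RR:=\T\setminus\T'$, and let $Z$ be the set of vertices of the elements in $\RR$.
By \eqref{eq:refined} and (\ref{G1}),
\begin{equation*}
 \sum_{z\in Z}\eta_z^2\leq\eta_\T(\Lambda_{\T'})^2\qquad\text{and}\qquad\eta_\T(\nabla)^2\lesssim\sum_z\eta_z^2 .
\end{equation*}
Hence it suffices to prove that
\begin{equation}\label{eq:toshow}
 \sum_z\eta_z^2\lesssim\norm{r}_{X'}^2\qquad\text{and}\qquad|\langle r,v\rangle|\lesssim\Big(\sum_{z\in Z}\eta_z^2\Big)^{1/2}\norm{v}\quad\text{for all }v\in X_{\T'}.
\end{equation}

\emph{Step 1 (case $t=-s<0$).}
The first estimate holds because almost every point lies in $d+1$ patches.
For the second one, recall that $r$ is $L_2$-orthogonal to the polynomials of degree at most $m$ on every $T\in\T$. In particular, Lemma~\ref{lem:aux}(iii) gives
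\begin{equation}\label{eq:poincare}
 h_z^{-2s}\norm{r}_{L_2(\omega_z)}^2\lesssim\eta_z^2 .
\end{equation}
Let $\beta_T$ be the product of the barycentric coordinates of $T$, extended by zero.
For $z\in Z$ and an unrefined element $T\in\T\cap\T'$ with $z\in T$, let $P$ be the polynomial of degree at most $m$ with
\begin{equation*}
 \int_T\beta_T\,P\,Q=\int_T\varphi_z\,r\,Q\qquad\text{for all polynomials $Q$ of degree at most $m$},
\end{equation*}
and put $b_{z,T}:=\beta_TP$.
Taking $Q=P$ and using the equivalence of norms on polynomials, we get $\norm{P}_{L_2(T)}\lesssim\norm{r}_{L_2(T)}$.
Consequently, the supremum norm of $b_{z,T}$ and $h_z$ times its Lipschitz constant are both $\lesssim h_z^{-d/2}\norm{r}_{L_2(T)}$.
Now define
\begin{equation*}
 w_z:=\varphi_zr-\sum_{T\in\T\cap\T',\ z\in T}b_{z,T}\qquad\text{and}\qquad w:=\sum_{z\in Z}w_z .
\end{equation*}
We apply Lemma~\ref{lem:aux}(i) with $g=r$ to the first term of $w_z$, and with $g=1$ and $\omega=T$ to the normalized functions $b_{z,T}$. Together with \eqref{eq:poincare} and $h_z\lesssim1$ this yields $\norm{w_z}_{H^s(\Gamma)}\lesssim\eta_z$. Thus, by Lemma~\ref{lem:aux}(ii),
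\begin{equation*}
 \norm{w}_{H^s(\Gamma)}^2\lesssim\sum_{z\in Z}\eta_z^2 .
\end{equation*}
On every $T\in\RR$ we have $w=r$, because all vertices of $T$ belong to $Z$.
On every $T\in\T\cap\T'$ a function $v\in X_{\T'}$ is a polynomial, so that $\int_Twv=0=\int_Trv$.
Hence $|\langle r,v\rangle|=|\langle w,v\rangle|\leq\norm{w}_{H^s(\Gamma)}\norm{v}$, which proves \eqref{eq:toshow}.

\emph{Step 2 (case $0\leq t\leq1$, first estimate).}
By the finite overlap of the patches, the summation map $(v_z)_z\mapsto\sum_zv_z$ is uniformly bounded from the $\ell_2$-sum of the spaces $L_2(\omega_z)$ to $L_2(\Gamma)$, and from the $\ell_2$-sum of the spaces $H_z$ to $H_0^1(\Gamma)$.
By interpolation it is uniformly bounded from the $\ell_2$-sum of the spaces $Y_z$ to $X$.
Choose $v_z\in Y_z$ with $\norm{v_z}_{Y_z}=\eta_z$ and $\langle r,v_z\rangle=\eta_z^2$. Then
\begin{equation*}
 \sum_z\eta_z^2=\Big\langle r,\sum_zv_z\Big\rangle\lesssim\norm{r}_{X'}\Big(\sum_z\eta_z^2\Big)^{1/2}.
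\end{equation*}

\emph{Step 3 (case $0\leq t\leq1$, second estimate).}
We use a Scott--Zhang type operator $I\colon L_2(\Gamma)\to X_\T$ \cite{SZ90}, adapted to $\RR$ as in \cite{CKNS08}.
For every Lagrange node $y\notin\partial\Gamma$ choose an element $T_y\in\T$ which contains $y$, unrefined if possible. Let $(Iv)(y)$ be the value at $y$ of the $L_2(T_y)$-projection of $v$ onto the polynomials of degree at most $m$, and put $(Iv)(y):=0$ at boundary nodes.
Independently of these choices, $I$ is uniformly bounded on $L_2(\Gamma)$, and the Poincar\'e and Friedrichs inequalities on element patches give the standard estimate
\begin{equation*}
 \sum_z\Big(h_z^{-2}\norm{v-Iv}_{L_2(\omega_z)}^2+\norm{\nabla(v-Iv)}_{L_2(\omega_z)}^2\Big)\lesssim\norm{v}_{H^1(\Gamma)}^2,\qquad v\in H_0^1(\Gamma).
\end{equation*}
So $v\mapsto(\varphi_z(v-Iv))_z$ is uniformly bounded from $L_2(\Gamma)$ and from $H_0^1(\Gamma)$ into the respective $\ell_2$-sums of Step~2. Interpolation yields
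\begin{equation*}
 \sum_z\norm{\varphi_z(v-Iv)}_{Y_z}^2\lesssim\norm{v}^2,\qquad v\in X .
\end{equation*}
If $v\in X_{\T'}$, then $Iv=v$ on every unrefined element, by the choice of the $T_y$. Thus $\varphi_z(v-Iv)=0$ unless $z\in Z$. By Galerkin orthogonality,
\begin{equation*}
 \langle r,v\rangle=\langle r,v-Iv\rangle=\sum_{z\in Z}\langle r,\varphi_z(v-Iv)\rangle,
\end{equation*}
and the Cauchy--Schwarz inequality completes the proof of \eqref{eq:toshow}.
\end{proof}

\begin{proof}[Proof (of Proposition~\ref{prop:sharp})]
Put $M:=jn$ and let $\mathbf 1\in\R^M$ be the vector of ones. For $S\subseteq\{1,\ldots,M\}$ with $\#S=n$ and indicator vector $\mathbf 1_S$, define
\begin{equation*}
 \mathbf A_S:=\mathbf I+\frac1M\mathbf 1\mathbf 1^\top-\frac1n\mathbf 1_S\mathbf 1_S^\top\qquad\text{and}\qquad\mathbf f:=\frac nM\mathbf 1 .
\end{equation*}
The two rank-one terms are the orthogonal projections onto unit vectors with inner product $j^{-1/2}$. So the extreme eigenvalues of $\mathbf A_S$ are $1\pm\sqrt{1-1/j}$, and the condition number is at most $4j$.
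The solution is $\mathbf u=\mathbf 1_S$, and $\norm{\mathbf u}_{\mathbf A_S}^2=n^2/M$.

Every column with index $\lambda\notin S$ equals $\mathbf e_\lambda+M^{-1}\mathbf 1$, and hence does not depend on $S$.
Run the rule with $\mathbf f$ and these columns. Let $\Lambda$ be the union of all sets it produces with at most $M-n$ elements; by nestedness $\#\Lambda\leq M-n$. Choose $S$ disjoint from $\Lambda$.
For the system $\mathbf A_S\mathbf u=\mathbf f$ the rule then produces the same sets, up to and including the first one with more than $M-n$ elements.
For $\Lambda_k\subseteq\Lambda$ with $N$ elements, the Galerkin solution is $\mathbf u_{\Lambda_k}=\frac{n}{M+N}\mathbf 1_{\Lambda_k}$. Therefore
\begin{equation*}
 \norm{\mathbf u-\mathbf u_{\Lambda_k}}_{\mathbf A_S}^2=\frac{n^2}{M}-\frac{n^2N}{M(M+N)}\geq\frac{n^2}{2M}. \qedhere
\end{equation*}
\end{proof}

\small
\begin{thebibliography}{99}

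\bibitem{ADK09} A.~Aggarwal, A.~Deshpande, and R.~Kannan. Adaptive sampling for $k$-means clustering. In {\em APPROX-RANDOM 2009}, Lecture Notes in Comput. Sci. 5687, pages 15--28. Springer, 2009.

\bibitem{Bi18} P.~Binev. Tree approximation for $hp$-adaptivity. {\em SIAM J. Numer. Anal.}, 56:3346--3357, 2018.

\bibitem{BDD04} P.~Binev, W.~Dahmen, and R.~DeVore. Adaptive finite element methods with convergence rates. {\em Numer. Math.}, 97:219--268, 2004.

\bibitem{BD04} P.~Binev and R.~DeVore. Fast computation in adaptive tree approximation. {\em Numer. Math.}, 97:193--217, 2004.

\bibitem{BFV23} P.~Binev, F.~Fierro, and A.~Veeser. Near-best adaptive approximation on conforming meshes. {\em Constr. Approx.}, 57:327--349, 2023.

\bibitem{Br23} P.~Bringmann. How to prove optimal convergence rates for adaptive least-squares finite element methods. {\em J. Numer. Math.}, 31:43--58, 2023.

\bibitem{CLMM94} Z.~Cai, R.~Lazarov, T.~A. Manteuffel, and S.~F. McCormick. First-order system least squares for second-order partial differential equations: Part~I. {\em SIAM J. Numer. Anal.}, 31:1785--1799, 1994.

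\bibitem{CFPP14} C.~Carstensen, M.~Feischl, M.~Page, and D.~Praetorius. Axioms of adaptivity. {\em Comput. Math. Appl.}, 67:1195--1253, 2014.

\bibitem{CKNS08} J.~M. Casc\'on, C.~Kreuzer, R.~H. Nochetto, and K.~G. Siebert. Quasi-optimal convergence rate for an adaptive finite element method. {\em SIAM J. Numer. Anal.}, 46:2524--2550, 2008.

\bibitem{CDD01} A.~Cohen, W.~Dahmen, and R.~DeVore. Adaptive wavelet methods for elliptic operator equations: Convergence rates. {\em Math. Comp.}, 70:27--75, 2001.

\bibitem{CDD02} A.~Cohen, W.~Dahmen, and R.~DeVore. Adaptive wavelet methods II: Beyond the elliptic case. {\em Found. Comput. Math.}, 2:203--245, 2002.

\bibitem{CDD17} A.~Cohen, W.~Dahmen, and R.~DeVore. Orthogonal matching pursuit under the restricted isometry property. {\em Constr. Approx.}, 45:113--127, 2017.

\bibitem{CDN12} A.~Cohen, R.~DeVore, and R.~H. Nochetto. Convergence rates of AFEM with $H^{-1}$ data. {\em Found. Comput. Math.}, 12:671--718, 2012.

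\bibitem{DW15} S.~Dahlke and M.~Weimar. Besov regularity for operator equations on patchwise smooth manifolds. {\em Found. Comput. Math.}, 15:1533--1569, 2015.

\bibitem{DHS07} W.~Dahmen, H.~Harbrecht, and R.~Schneider. Adaptive methods for boundary integral equations: Complexity and convergence estimates. {\em Math. Comp.}, 76:1243--1274, 2007.

\bibitem{DeV98} R.~A. DeVore. Nonlinear approximation. {\em Acta Numer.}, 7:51--150, 1998.

\bibitem{DKS16} L.~Diening, C.~Kreuzer, and R.~Stevenson. Instance optimality of the adaptive maximum strategy. {\em Found. Comput. Math.}, 16:33--68, 2016.

\bibitem{Do96} W.~D\"orfler. A convergent adaptive algorithm for Poisson's equation. {\em SIAM J. Numer. Anal.}, 33:1106--1124, 1996.

\bibitem{EGSV22} A.~Ern, T.~Gudi, I.~Smears, and M.~Vohral\'ik. Equivalence of local- and global-best approximations, a simple stable local commuting projector, and optimal $hp$ approximation estimates in $H(\mathrm{div})$. {\em IMA J. Numer. Anal.}, 42:1023--1049, 2022.

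\bibitem{Fa02} B.~Faermann. Localization of the Aronszajn--Slobodeckij norm and application to adaptive boundary element methods. Part~II. The three-dimensional case. {\em Numer. Math.}, 92:467--499, 2002.

\bibitem{Fe22} M.~Feischl. Inf-sup stability implies quasi-orthogonality. {\em Math. Comp.}, 91:2059--2094, 2022.

\bibitem{FFMPS14} M.~Feischl, T.~F\"uhrer, G.~Mitscha-Eibl, D.~Praetorius, and E.~P. Stephan. Convergence of adaptive BEM and adaptive FEM-BEM coupling for estimators without $h$-weighting factor. {\em Comput. Methods Appl. Math.}, 14:485--508, 2014.

\bibitem{FKMP13} M.~Feischl, M.~Karkulik, J.~M. Melenk, and D.~Praetorius. Quasi-optimal convergence rate for an adaptive boundary element method. {\em SIAM J. Numer. Anal.}, 51:1327--1348, 2013.

\bibitem{FP20} T.~F\"uhrer and D.~Praetorius. A short note on plain convergence of adaptive least-squares finite element methods. {\em Comput. Math. Appl.}, 80:1619--1632, 2020.

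\bibitem{GP22} G.~Gantner and D.~Praetorius. Plain convergence of adaptive algorithms without exploiting reliability and efficiency. {\em IMA J. Numer. Anal.}, 42:1434--1453, 2022.

\bibitem{Ga13} T.~Gantumur. Adaptive boundary element methods with convergence rates. {\em Numer. Math.}, 124:471--516, 2013.

\bibitem{GHS07} T.~Gantumur, H.~Harbrecht, and R.~Stevenson. An optimal adaptive wavelet method without coarsening of the iterands. {\em Math. Comp.}, 76:615--629, 2007.

\bibitem{IP21} M.~Innerberger and D.~Praetorius. Instance-optimal goal-oriented adaptivity. {\em Comput. Methods Appl. Math.}, 21:109--126, 2021.

\bibitem{KPP13} M.~Karkulik, D.~Pavlicek, and D.~Praetorius. On 2D newest vertex bisection: Optimality of mesh-closure and $H^1$-stability of $L_2$-projection. {\em Constr. Approx.}, 38:213--234, 2013.

\bibitem{KS13} S.~Kestler and R.~Stevenson. An efficient approximate residual evaluation in the adaptive tensor product wavelet method. {\em J. Sci. Comput.}, 57:439--463, 2013.

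\bibitem{KS16} C.~Kreuzer and M.~Schedensack. Instance optimal Crouzeix--Raviart adaptive finite element methods for the Poisson and Stokes problems. {\em IMA J. Numer. Anal.}, 36:593--617, 2016.

\bibitem{McL00} W.~McLean. {\em Strongly Elliptic Systems and Boundary Integral Equations}. Cambridge University Press, 2000.

\bibitem{PRS20} D.~Praetorius, M.~Ruggeri, and E.~P. Stephan. The saturation assumption yields optimal convergence of two-level adaptive BEM. {\em Appl. Numer. Math.}, 152:105--124, 2020.

\bibitem{SZ90} L.~R. Scott and S.~Zhang. Finite element interpolation of nonsmooth functions satisfying boundary conditions. {\em Math. Comp.}, 54:483--493, 1990.

\bibitem{St07} R.~Stevenson. Optimality of a standard adaptive finite element method. {\em Found. Comput. Math.}, 7:245--269, 2007.

\bibitem{St08} R.~Stevenson. The completion of locally refined simplicial partitions created by bisection. {\em Math. Comp.}, 77:227--241, 2008.

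\bibitem{We16} M.~Weimar. Almost diagonal matrices and Besov-type spaces based on wavelet expansions. {\em J. Fourier Anal. Appl.}, 22:251--284, 2016. arXiv:1408.4581.

\bibitem{Zh11} T.~Zhang. Sparse recovery with orthogonal matching pursuit under RIP. {\em IEEE Trans. Inform. Theory}, 57:6215--6221, 2011.

\end{thebibliography}

\end{document}
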